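\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[left=3cm, right=3cm, top=3cm, bottom=3.5cm]{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{On the existence and uniqueness of steady gravity currents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the free boundary problem of von K\'arm\'an and Benjamin
for a layer of heavy fluid that advances without dissipation along the
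bottom of a channel. We show that, up to translations, there is exactly
one solution for each depth not exceeding half the height of the
channel, and none for larger depths. The solution of half depth is
Benjamin's current. Its interface is strictly concave and meets the
bottom at a stagnation point, with an angle of $\pi/3$. The solutions
are obtained as connecting orbits of least action on a critical level of
the flow force.
\end{abstract}

\section{Introduction}

Let $S=\R\times(0,1)$ be a channel and $T=\R\times\{1\}$ its lid. A
heavy ideal fluid advances with constant speed along the bottom of $S$
and displaces a lighter one. In the frame of the front the heavy fluid
is at rest, and the light fluid flows over it irrotationally with
velocity $(\psi_y,-\psi_x)$. Units are chosen so that the reduced
gravity is $1$. By a \emph{gravity current of depth} $h\in(0,1)$ we mean
a pair $(\Gamma,\psi)$ with the following properties.
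\begin{description}
\item[H] The interface $\Gamma\subset S$ is the image of a $C^2$
embedding of $(0,+\infty)$. At one end it converges to a point
$(x_0,0)$, the \emph{nose}. At the other end $x\to+\infty$ and $y\to h$.
We denote by $\Omega$ the component of $S\setminus\Gamma$ adjacent to
$T$.
\item[H$_1$] The function $\psi\in C(\overline\Omega)\cap
C^1(\Omega\cup\Gamma)$ has bounded gradient and, for some $Q>0$ and
$b\in\R$,
\begin{equation}\label{FB}
\begin{split}
&\Delta\psi=0\ \text{ in }\Omega,\qquad \psi=Q\ \text{ on }T,\qquad
\psi=0\ \text{ on }\partial\Omega\setminus T,\\
&|\nabla\psi|^2=2(y+b)\ \text{ on }\Gamma.
\end{split}
\end{equation}
Moreover, uniformly in $y$,
\begin{equation}\label{far}
\lim_{x\to-\infty}\nabla\psi=(0,Q),\qquad
\lim_{x\to+\infty}\nabla\psi=\Bigl(0,\frac{Q}{1-h}\Bigr).
\end{equation}
\end{description}
The last condition in (\ref{FB}) is the continuity of the pressure. The
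speed $Q$ of the front and the Bernoulli constant $b$ are among the
unknowns. Hypothesis $\mathbf{H}$ allows the interface to oscillate or
to overhang, and asks for no regularity at the nose.

\smallbreak
The next two theorems determine all gravity currents.

\begin{theorem}\label{exist}
For each $h\in(0,\frac12]$ there is a gravity current of depth $h$, with
nose at the origin and
\begin{equation}\label{Qb}
Q=1-h,\qquad b=\tfrac12-h.
\end{equation}
Its interface is the graph of an analytic function
$\eta:(0,+\infty)\to(0,h)$ with $\eta'>0$. We have $\psi\in
C^1(\overline\Omega)$ and $\psi_x<0$ in $\Omega\cup\Gamma$. Moreover
\begin{enumerate}
\item if $h=\frac12$, then $\nabla\psi(0,0)=0$, $\eta'(0^+)=\sqrt3$ and
$\eta$ is strictly concave;
\item if $h<\frac12$, then $\eta'(0^+)=0$ and there is $\bar x>0$ such
that $\eta$ is strictly convex in $(0,\bar x)$ and strictly concave in
$(\bar x,+\infty)$.
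\end{enumerate}
\end{theorem}

\begin{theorem}\label{unique}
Let $(\Gamma,\psi)$ satisfy $\mathbf{H}$ and $\mathbf{H}_1$. Then
$h\leq\frac12$, and $(\Gamma,\psi)$ is a horizontal translate of the
current of depth $h$ in Theorem \ref{exist}.
\end{theorem}

In the classical formulation the nose is required to be a stagnation
point, that is $b=0$. In this case the theorems read as follows.

\begin{corollary}\label{Benj}
Up to translations there is exactly one gravity current with a
stagnation point at the nose. It fills half of the channel, has speed
$\frac12$, and its interface is strictly concave and meets the bottom at
the angle $\pi/3$.
\end{corollary}

The angle $\pi/3$ was predicted in 1940 by von K\'arm\'an \cite{K}
through a formal local argument. Benjamin \cite{B} showed in 1968 that
the balance of momentum forces the values $h=Q=\frac12$, and computed an
approximate profile. Related flows, including those that leave the wall
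tangentially, have been computed numerically, see \cite{AV} and
\cite{DV}. As far as we know, the existence of an exact solution of
Benjamin's problem has remained open.

The closest rigorous work concerns bores, that is fronts between two
moving layers whose interface stays away from the walls. Small bores
were constructed in \cite{AT}, and global branches by Chen, Walsh and
Wheeler in \cite{CWW1}. In \cite{CWW2} the same authors prove that,
along the branch of bores of depression, either the interface overturns
or the bores converge to a gravity current. In the second case they
determine the contact angle, and so confirm the prediction of von
K\'arm\'an. Which of the two cases occurs is not decided there.
Theorem \ref{exist} gives existence with no alternative, for every
possible depth, and describes the whole interface.

\begin{corollary}\label{nohead}
The interface of a gravity current never overhangs and stays below its
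asymptotic height. The contact angle is $0$ or $\pi/3$, and the light
fluid has no stagnation point other than, possibly, the nose.
\end{corollary}
\begin{proof}
Only the last statement needs a comment. We have $\psi_x<0$ in
$\Omega\cup\Gamma$, and Hopf's lemma gives $\psi_y>0$ on the walls away
from the nose.
\end{proof}

The statements on the angle and on concavity in Corollary \ref{Benj} are
the counterparts of the two conjectures of Stokes on the water wave of
greatest height, for which we refer to \cite{AFT}, \cite{VW} and
\cite{PT}.

Our method comes from the paper \cite{FGN} of Fusco, Gronchi and Novaga.
They find orbits of $\ddot u=U_x(u)$ on a critical level of the energy
by minimizing the action, with no constraint on the time, among the
paths that join different components of $\{U=0\}$. Local comparisons
then decide how the minimizer ends: it reaches a regular point in finite
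time and a critical point in infinite time. We regard $x$ as time and
the profile $\psi(x,\cdot)$ as position. The energy is then, up to sign,
the flow force, as is well known for water waves \cite{BM}. The
observation that makes the method work is that, under (\ref{Qb}), the
two uniform flows in (\ref{far}) are exactly the global minimizers of
the corresponding potential $U$, see Lemma \ref{pot}. The downstream
flow is a critical point with respect to the height of the interface and
the upstream flow is not. Accordingly, the interface reaches the bottom
at a finite value of $x$.

Since $U$ is a discontinuous functional on a function space, the results
of \cite{FGN} cannot be quoted and we give full proofs. The action is a
functional of Alt--Caffarelli type \cite{AC}. Such functionals were
applied to other flows with gravity in \cite{ACF} and \cite{AL}.

\section{Proof of Theorems \ref{exist} and \ref{unique}}

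We need the following facts from \cite[Sections 2, 3 and 8]{AC}. The
analyticity in (iii) rests on \cite{KN}.

\begin{lemma}\label{AC}
Let $\omega$ be positive and analytic in an open set $D\subset\R^2$. Let
$u\in H^1_{loc}(D)$, $u\geq0$, minimize
$\int(|\nabla u|^2+\omega^2\one_{\{u>0\}})$ with respect to compactly
supported perturbations, and let $B_r=B_r(P)\Subset D$ be a disc. Then
\begin{enumerate}
\item $u$ is locally Lipschitz and is harmonic in $\{u>0\}$. If
$u(P)>0$, then $|\nabla u(P)|\leq
C(\sup_{B_r}\omega+r^{-1}\sup_{B_r}u)$ with an absolute constant $C$.
\item There is $c>0$, depending only on positive lower and upper bounds
for $\omega$ in $B_r$, such that $\sup_{B_r}u\leq cr$ implies $u(P)=0$.
\item $D\cap\partial\{u>0\}$ is locally an analytic curve with $\{u>0\}$
on one side. The restriction of $u$ to $\{u>0\}$ extends analytically
across this curve, and $|\nabla u|=\omega$ on it.
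\end{enumerate}
\end{lemma}

\noindent Derivatives on a free boundary are always taken from the
positive side. We shall use without comment that the maximum principle
holds for bounded harmonic functions in any open subset of $S$.

\smallbreak
Fix $h\in(0,\frac12]$ and define $Q$ and $b\geq0$ by (\ref{Qb}). On the
set of profiles
\[
X=\{v\in H^1(0,1):\ v\geq0,\ v(0)=0,\ v(1)=Q\}
\]
we consider the potential
\[
U(v)=\int_0^1\Bigl(\frac12v'^2+(y+b)\one_{\{v>0\}}\Bigr)dy
-\frac{Q^2+1}{2}-b.
\]
For $s\in[0,1)$ let $\ell_s(y)=Q(y-s)^+/(1-s)$, and set
\[
\psi_-(y)=\ell_0(y)=Qy,\qquad \psi_+(y)=\ell_h(y)=(y-h)^+.
\]
Observe that $\psi_+\leq\psi_-$. We write $\|\cdot\|$ for the norm of
$L^2(0,1)$.

\begin{lemma}\label{pot}
Let $v\in X$ and let $s$ be the largest zero of $v$. Then
\begin{equation}\label{dec}
U(v)=\frac{s(s-h)^2}{2(1-s)}+\frac12\|v'-\ell_s'\|^2
+\int_0^s(y+b)\one_{\{v>0\}}dy.
\end{equation}
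In particular $U\geq0$ and $U(\psi_\pm)=0$. If $U(v_k)\to0$, the $H^1$
distance of $v_k$ from $\{\psi_-,\psi_+\}$ tends to zero.
\end{lemma}
\begin{proof}
Since $v-\ell_s$ vanishes at $s$ and at $1$, we have
$\|v'\|^2=\|v'-\ell_s'\|^2+Q^2/(1-s)$. Also $v>0$ in $(s,1]$. Hence
(\ref{dec}) follows from
\[
\frac{Q^2}{2(1-s)}-\frac{Q^2}{2}-\frac{s^2}{2}-bs
=\frac{s\,[Q^2-(s+2b)(1-s)]}{2(1-s)},
\]
because by (\ref{Qb}) the expression in square brackets is $(s-h)^2$.
The remaining statements follow from (\ref{dec}).
\end{proof}

We introduce the admissible set
\[
\U=\bigl\{u\in H^1_{loc}(\overline S):\ u(x,\cdot)\in X\text{ for a.e. }x,\
\lim_{x\to\pm\infty}\|u(x,\cdot)-\psi_\pm\|=0\bigr\}
\]
and the action
\[
\A(u)=\int_\R\Bigl(\frac12\|u_x(x,\cdot)\|^2+U(u(x,\cdot))\Bigr)dx.
\]
Linear interpolation between $\psi_-$ and $\psi_+$ shows that
$a_0=\inf_\U\A$ is finite.

\begin{lemma}\label{min}
There is $\psi\in\U$, nonincreasing in $x$, such that $\A(\psi)=a_0$ and
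$\psi_+\leq\psi\leq\psi_-$.
\end{lemma}
\begin{proof}
1. For $L>0$ let $\U_L$ consist of those $u\in\U$ for which
$\psi_+\leq u\leq\psi_-$ and $u=\psi_\pm$ for $\pm x\geq L$. We claim
that $\inf_{\U_L}\A\to a_0$ as $L\to+\infty$.

Let $u\in\U$ have finite action. There are $x_k^\pm\to\pm\infty$ such
that $v_k^\pm=u(x_k^\pm,\cdot)$ satisfies $U(v_k^\pm)\to0$. By Lemma
\ref{pot}, $v_k^\pm\to\psi_\pm$ in $H^1$. Beyond $x_k^\pm$ replace $u$
by the path that goes linearly from $v_k^\pm$ to $\psi_\pm$ in unit time
and then stays at $\psi_\pm$. The action of the new pieces tends to
zero. This is clear except for the term $\one_{\{v>0\}}$ in the right
piece. There the positivity set is contained in $\{v_k^+>0\}\cup(h,1]$,
and $\int_0^h(y+b)\one_{\{v_k^+>0\}}dy\to0$ by (\ref{dec}). Next, for
$v,w\in X$,
\begin{equation}\label{lattice}
U(\max\{v,w\})+U(\min\{v,w\})=U(v)+U(w).
\end{equation}
Since $U\geq0=U(\psi_\pm)$, truncation from below by $\psi_+$ and from
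above by $\psi_-$ does not increase $U$. It does not increase $|u_x|$
either, and the claim follows.

2. By the direct method $\A$ has minimizers in $\U_L$, and they form a
compact subset of $L^2((-L,L)\times(0,1))$. Let $u_L$ be one with the
largest integral over this rectangle. For $\tau>0$ set
$u^\tau(x,y)=u_L(x+\tau,y)$. Then $\max\{u_L,u^\tau\}$ belongs to
$\U_L$, and so does a translate of $\min\{u_L,u^\tau\}$. The identity
(\ref{lattice}) holds for $\A$ as well, so $\max\{u_L,u^\tau\}$ is a
minimizer. By the choice of $u_L$ we get $u^\tau\leq u_L$, that is $u_L$
is nonincreasing in $x$.

3. Translate $u_L$ in such a way that
\begin{equation}\label{norm}
\int_0^1u_L(0,y)dy=\frac12\int_0^1(\psi_-+\psi_+)dy.
\end{equation}
Along a sequence $L\to+\infty$ these maps converge, weakly in
$H^1_{loc}(\overline S)$ and almost everywhere, to a map $\psi$. It is
nonincreasing in $x$, lies between $\psi_+$ and $\psi_-$ and satisfies
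(\ref{norm}). Lower semicontinuity on bounded intervals gives
$\A(\psi)\leq a_0$. By monotonicity $\psi(x,\cdot)$ has limits in $L^2$
as $x\to\pm\infty$. They belong to $\{\psi_-,\psi_+\}$, by Lemma
\ref{pot} and the finiteness of the action. By (\ref{norm}) the limit at
$\pm\infty$ is $\psi_\pm$. Hence $\psi\in\U$.
\end{proof}

Let $\psi$ be as in Lemma \ref{min} and set $\Omega=\{\psi>0\}\cap S$,
$\Gamma=S\cap\partial\Omega$. The positive part of a compactly supported
perturbation of $\psi$ belongs to $\U$. Therefore Lemma \ref{AC} applies
in $S$ with $\omega=\sqrt{2(y+b)}$.

The gradient of $\psi$ is bounded. For $y\leq\frac23$ this follows from
Lemma \ref{AC}(i) with $r=y/3$ and from $\psi\leq Qy$. For
$y\geq\frac23$ it follows by reflection across $T$, since $\psi$ is
harmonic in $\{y>h\}$. In particular $\psi(x,\cdot)\to\psi_\pm$
uniformly as $x\to\pm\infty$.

The function $B=\frac12|\nabla\psi|^2-(y+b)$ vanishes on $\Gamma$. Hence
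$\nabla B=\mu\nabla\psi$ on $\Gamma$ for some function $\mu$. The first
component of this identity is
\begin{equation}\label{robin}
\nabla\psi\cdot\nabla\psi_x=\mu\psi_x\quad\text{on }\Gamma.
\end{equation}

\begin{lemma}\label{graph}
We have $\psi_x<0$ in $\Omega\cup\Gamma$. There is an analytic function
$f:(0,h)\to\R$, with $f(y)\to+\infty$ as $y\to h$, such that
\[
\Gamma=\{(f(y),y):0<y<h\},\qquad
S\setminus\Omega=\{(x,y):0<y<h,\ x\geq f(y)\}.
\]
\end{lemma}
\begin{proof}
By monotonicity $\Omega=\{x<f(y)\}$ for some
$f:(0,1)\to[-\infty,+\infty]$. The uniform convergence to $\psi_-$ shows
that $f>-\infty$ and that $\Omega$ is connected. The strong maximum
principle then gives $\psi_x<0$ in $\Omega$. If $\psi_x$ vanished at a
point of $\Gamma$, so would its normal derivative, by (\ref{robin}).
This is excluded by Hopf's lemma.

Thus $\Gamma$ crosses horizontal lines transversally, and $f$ is finite
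and analytic near each point where it is finite. For $y>h$ we have
$f(y)=+\infty$ because $\psi\geq\psi_+$, and hence also $f(h)=+\infty$.
For $y<h$ we have $f(y)<+\infty$, by Lemma \ref{AC}(ii) and the uniform
convergence to $\psi_+$. Finally $f(y)\to+\infty$ as $y\to h$, since
$\Omega$ is open and contains the line $y=h$.
\end{proof}

The weight $y+b$ favors having the set $\{\psi>0\}$ near the bottom, so
overhanging cannot be excluded by a rearrangement in $y$. We use instead
a bound for the vertical velocity, together with a change of the time
scale like the one that gives the conservation of energy in \cite{FGN}.

\begin{lemma}\label{noover}
We have $f'>0$ in $(0,h)$.
\end{lemma}
\begin{proof}
1. The function $G=-\psi_x-\sqrt{2(y+b)}$ satisfies $\Delta G>0$ in
$\Omega$ and $G\leq0$ on $\Gamma$. Hence $G^+$, extended by zero, is
continuous and subharmonic in $S$. Moreover
\[
0\leq M(y):=\int_\R G^+dx\leq-\int_\R\psi_x\,dx=\psi_-(y)-\psi_+(y).
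\]
Test the inequality $\Delta G^+\geq0$ with $\chi(x/R)\zeta(y)$, where
$\chi,\zeta\geq0$ are smooth with compact support and $\chi=1$ near $0$.
Letting $R\to+\infty$ we get $M''\geq0$ in the sense of distributions.
Since $M$ tends to zero at both ends of $(0,1)$, it vanishes almost
everywhere. Therefore $G\leq0$, that is
\begin{equation}\label{vert}
\tfrac12\psi_x^2\leq(y+b)\one_{\{\psi>0\}}\quad\text{a.e. in }S.
\end{equation}

2. Let $y_1\in(0,h)$, $x_1=f(y_1)$ and
$\Pi=(x_1,+\infty)\times(0,y_1)$. The map $\psi$ vanishes on both
horizontal sides of $\Pi$. By (\ref{dec}) the quantities
\[
K=\int_\Pi\frac12\psi_x^2,\qquad
V=\int_\Pi\Bigl(\frac12\psi_y^2+(y+b)\one_{\{\psi>0\}}\Bigr)
\]
are at most $a_0$. For $\lambda>0$ replace $\psi$, in $\Pi$ only, by
$\psi(x_1+(x-x_1)/\lambda,y)$. The new map belongs to $\U$ and has
action $a_0+(\lambda^{-1}-1)K+(\lambda-1)V$. This is least for
$\lambda=1$, so $K=V$. By (\ref{vert}) it follows that $\psi_y=0$, and
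hence $\psi=0$, in $\Pi$. Thus $f\leq f(y_1)$ in $(0,y_1)$, and we have
shown that $f'\geq0$.

3. Suppose $f'(y_1)=0$. Then also $f''(y_1)=0$. Differentiating
$\psi(f(y),y)=0$ twice we find $\psi_y=\psi_{yy}=0$ at $P=(f(y_1),y_1)$.
Hence $G(P)=0$ and $G_x(P)=-\psi_{xx}(P)=0$. But $G<0$ in $\Omega$ and
the normal to $\Gamma$ at $P$ is horizontal. This contradicts Hopf's
lemma.
\end{proof}

Next we show that the interface reaches the bottom in finite time. The
reason is the inequality $Q^2-2b=h^2>0$, which says that $s=0$ is a
simple zero of the first term in (\ref{dec}).

\begin{lemma}\label{finite}
The limit $f(0^+)$ is finite.
\end{lemma}
\begin{proof}
Choose $m\in(\sqrt{2b},Q)$ and then $r\in(0,h)$ so small that
\[
2(r+b)<m^2,\qquad m(1+2r^2)<Q.
\]
Since $\psi(x,r)\to Qr$ as $x\to-\infty$, there is $x_1$ such that
$\psi(x,r)>m(r+2r^3)$ for $x\leq x_1+1$. In the rectangle
$\mathcal R=[x_1-1,x_1+1]\times[0,r]$ consider the harmonic function
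\[
v=m\bigl(y+2r(y^2-(x-x_1)^2)\bigr).
\]
It satisfies $v_y\geq m$. It is nonpositive on the bottom and on the
vertical sides of $\mathcal R$, and smaller than $\psi$ on the top.

Suppose that $v-\psi$ has a positive maximum in $\mathcal R$. This is
not attained on $\partial\mathcal R$, nor in the interior of
$\{\psi=0\}$. By the strong maximum principle it is then attained at
some $P\in\Gamma$. Moving upwards from $P$ we get $\psi_y(P)\geq
v_y(P)\geq m$, whereas $|\nabla\psi(P)|^2\leq2(r+b)<m^2$. Hence
$v\leq\psi$ in $\mathcal R$. In particular $\psi(x_1,y)>0$ for
$y\in(0,r]$, so $f>x_1$.
\end{proof}

After a translation we have $f(0^+)=0$. Then $\Gamma$ is the graph of
the analytic function $\eta=f^{-1}:(0,+\infty)\to(0,h)$, and $\eta'>0$.
Let $\Lambda=(-\infty,0)\times\{0\}$. The function $\psi$ extends
harmonically across $\Lambda$ and $T$. Hopf's lemma, applied to $\psi$
and to $\psi_x$, gives
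\begin{equation}\label{walls}
\psi_y>0\ \text{ on }\Lambda,\qquad \psi_{xy}>0\ \text{ on }T.
\end{equation}

To study the shape of $\Gamma$ we use the invariance of the free
boundary condition under dilations centered on the line $y=-b$. For
$\sigma\in\R$ set
\[
Y=(x-\sigma,y+b),\qquad Z=\tfrac32\psi-Y\cdot\nabla\psi.
\]
The function $Z$ is harmonic in $\Omega$, and a computation gives
$\nabla\psi\cdot\nabla Z=B-Y\cdot\nabla B$. Hence
\begin{equation}\label{robinZ}
\nabla\psi\cdot\nabla Z=\mu Z\quad\text{on }\Gamma.
\end{equation}
Since $\psi_y=-f'\psi_x$ on $\Gamma$, the boundary values of $Z$ are
\begin{equation}\label{Zb}
Z=\begin{cases}
|\psi_x|\,(\xi(y)-\sigma)&\text{on }\Gamma,\\
-b\,\psi_y&\text{on }\Lambda,\\
\frac32Q-(1+b)\psi_y&\text{on }T,
\end{cases}
\qquad\text{where }\ \xi(y)=f(y)-(y+b)f'(y).
\end{equation}
By (\ref{walls}), $Z$ is strictly decreasing along $T$. The proof of the
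next lemma adapts the Liouville argument of \cite{BCN} for the quotient
of two solutions of a linear equation.

\begin{lemma}\label{nodal}
Each point of $\Gamma$ where $Z\neq0$ can be joined to a point of
$T\cup\Lambda$ by a simple arc, contained in $\Omega$ except for its end
points, on which $Z$ has no zero, end points included.
\end{lemma}
\begin{proof}
Let $N$ be the component of $\{Z\neq0\}$ in $\Omega\cup\Gamma$ that
contains the given point. It suffices to show that $Z\neq0$ somewhere on
$\overline N\cap(T\cup\Lambda)$. Assume the contrary.

The quotient $w=Z/\psi_x$ is smooth in $\Omega\cup\Gamma$. The field
$\psi_x^2\nabla w=\psi_x\nabla Z-Z\nabla\psi_x$ has zero divergence, and
is tangent to $\Gamma$ by (\ref{robin}) and (\ref{robinZ}). Let $\chi$
be a Lipschitz function with compact support in $S$. Testing with the
Lipschitz function $\chi^2w\one_N$ and using the Cauchy--Schwarz
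inequality we obtain
\begin{equation}\label{cacc}
\int_N\chi^2\psi_x^2|\nabla w|^2\leq4\int_NZ^2|\nabla\chi|^2.
\end{equation}
We remove the restriction on the support of $\chi$ in three steps.

First let $\chi$ have compact support in $\R^2\setminus\{0\}$, and set
$d=\min\{y,1-y\}$. If a point of $N\cap\operatorname{supp}\chi$ is close
to a wall, the closed vertical segment from it to the wall contains a
zero of $Z$, by our assumption. Hence $|Z|\leq Cd$ on
$N\cap\operatorname{supp}\chi$. Apply (\ref{cacc}) to
$\chi\min\{1,(d/\epsilon-1)^+\}$. The additional terms on the right are
$O(\epsilon)$, so (\ref{cacc}) holds for $\chi$.

Second, $Z$ is bounded near the origin and a point has zero capacity. A
logarithmic cut-off therefore extends (\ref{cacc}) to all $\chi$ with
compact support in $\overline S$.

Third, take $\chi=\min\{1,(2-|x|/R)^+\}$. Since $Z^2\leq
C(1+x^2\psi_x^2)$, the right hand side of (\ref{cacc}) is at most
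\[
\frac CR+C\int_{S\cap\{|x|>R\}}\psi_x^2.
\]
This tends to zero as $R\to+\infty$, because the action is finite.

It follows that $w$ is constant in $N$. By analyticity $Z$ is a multiple
of $\psi_x$ in all of $\Omega$, so it vanishes on $T$. But $Z$ is
strictly decreasing along $T$, a contradiction.
\end{proof}

\begin{lemma}\label{shape}
There is $\bar x\in[0,+\infty)$ such that $\eta$ is strictly convex in
$(0,\bar x)$ and strictly concave in $(\bar x,+\infty)$. If $b=0$, then
$\bar x=0$.
\end{lemma}
\begin{proof}
Given $y_j\in(0,h)$ with $\xi(y_j)\neq\sigma$, let $\gamma_j$ be an arc
from $(f(y_j),y_j)$ as in Lemma \ref{nodal}. On $\gamma_j$ the function
$Z$ has the sign of $\xi(y_j)-\sigma$, so arcs of opposite signs are
disjoint. By (\ref{Zb}) a positive arc ends on $T$. If a negative arc
also ends on $T$, it ends to the right of the positive one, because $Z$
decreases along $T$. Two disjoint arcs from $\Gamma$ to $T$ have their
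end points in the same order on $\Gamma$ and on $T$. Therefore
\begin{equation}\label{order}
y_i<y_j\ \text{ and }\ \xi(y_i)<\sigma<\xi(y_j)
\quad\Longrightarrow\quad\gamma_i\text{ ends on }\Lambda.
\end{equation}

If $b=0$, then $Z=0$ on $\Lambda$ and no arc ends there. Since $\sigma$
is arbitrary, (\ref{order}) shows that $\xi$ is nonincreasing.

If $b>0$, suppose that $y_1<y_2<y_3$ and
$\xi(y_2)<\sigma<\min\{\xi(y_1),\xi(y_3)\}$. By (\ref{order}) the arc
$\gamma_2$ ends on $\Lambda$. It must then meet $\gamma_1$, which
separates $(f(y_2),y_2)$ from $\Lambda$, and this is impossible. Hence
$\xi$ is first nondecreasing and then nonincreasing, where one of the
two intervals may be empty.

Now $\xi'=-(y+b)f''$, so $\eta''=-f''/f'^3$ has the sign of $\xi'$.
Being increasing and bounded, $\eta$ is not convex on a half-line. Being
analytic, it is then not affine on any interval. The lemma follows.
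\end{proof}

The behavior at the nose is found with the classical hodograph variables
of Levi-Civita. For the facts from function theory used below we refer
to \cite{G}.

\begin{lemma}\label{nose}
We have $\psi\in C^1(\overline\Omega)$. If $b>0$, then $\eta'(0^+)=0$.
If $b=0$, then $\eta'(0^+)=\sqrt3$ and $\nabla\psi(0,0)=0$.
\end{lemma}
\begin{proof}
Let $F$ be the conformal map of $\Omega$ onto $\R\times(0,Q)$ that
preserves the two ends and the origin. By Carath\'eodory's theorem it
extends to a homeomorphism of the closures, and it maps $\Lambda$ and
$\Gamma$ onto the negative and the positive real axis. The bounded
harmonic functions $\Im F$ and $\psi$ have the same boundary values, so
$F=\varphi+i\psi$ with $\varphi$ real. As $\psi_x<0$, we can write
\[
F'=\psi_y+i\psi_x=qe^{-i\theta},\qquad q>0,\quad0<\theta<\pi.
\]
On $\Lambda$ we have $\theta=0$. On $\Gamma$ we have $\tan\theta=\eta'$,
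$q^2=2(y+b)$ and $dy/d\varphi=q^{-1}\sin\theta$. Hence
\begin{equation}\label{q3}
q^3=(2b)^{3/2}+3\int_0^\varphi\sin\theta\,d\varphi'\quad\text{on }\Gamma.
\end{equation}

Set $\kappa=0$ if $b>0$ and $\kappa=\frac13$ if $b=0$. Using principal
branches, define
\begin{equation}\label{Phi}
\Phi=\log F'-\kappa\log(-F).
\end{equation}
The imaginary part of $\Phi$ is bounded. It vanishes on $\Lambda$ and
equals $\kappa\pi-\theta$ on $\Gamma$. Near the nose we regard $\Phi$ as
a function of $\zeta=\sqrt F$, which ranges in a small quarter of a
disc. Since $\Phi$ is real on the imaginary axis, the rule
$\Phi(-\bar\zeta)=\overline{\Phi(\zeta)}$ extends it holomorphically to
an upper half disc $D$. The extension is continuous in $\overline
D\setminus\{0\}$.

The boundary values of $\Re\Phi$ are continuous at $0$ too. Indeed, if
$b>0$ they are Lipschitz near $0$, by (\ref{q3}). If $b=0$, Lemma
\ref{shape} shows that along $\Gamma$ the angle $\theta$ has a limit
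$\theta_0\in(0,\frac\pi2]$ at the nose, and (\ref{q3}) gives
\begin{equation}\label{RePhi}
\Re\Phi=\tfrac13\log(q^3/\varphi)\to\tfrac13\log(3\sin\theta_0).
\end{equation}
A holomorphic function with bounded imaginary part in the unit disc
belongs to the Hardy space $H^2$, so its real part is the Poisson
integral of its boundary values. By conformal invariance $\Re\Phi$ is
continuous in $\overline D$.

We deduce that $\Phi$ is continuous at $0$. If $b>0$ this follows from
Privalov's theorem, by which the conjugate of a H\"older continuous
function is H\"older continuous. If $b=0$, then $\Phi$ is bounded and
has a limit at $0$ along each of the two real half-axes. By Lindel\"of's
theorem the two limits agree and $\Phi$ is continuous at $0$.

In both cases $\Phi(0)$ is real, so $\theta\to\kappa\pi$ along $\Gamma$.
Moreover $F'=(-F)^\kappa e^\Phi$ is continuous at the nose, and vanishes
there if $b=0$.
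\end{proof}

To conclude the proof of Theorem \ref{exist} we check (\ref{far}). The
harmonic function $\psi-\psi_-$ vanishes on $\Lambda\cup T$ and tends to
zero as $x\to-\infty$. By reflection and interior estimates so does its
gradient. In the same way $\nabla\psi\to(0,1)$ along $T$ as
$x\to+\infty$. By Lemma \ref{shape} we have $\eta'\to0$ as
$x\to+\infty$, and so along $\Gamma$
\[
\nabla\psi=\sqrt{\frac{2(\eta+b)}{1+\eta'^2}}\,(-\eta',1)\to(0,1).
\]
Given $\epsilon>0$, for large $R$ the maximum principle in
$\Omega\cap\{x>R\}$ now bounds $|\psi_x|$ and $|\psi_y-1|$ by
$\epsilon+Ce^{R-x}\cos y$. This proves (\ref{far}). The other statements
are contained in Lemmas \ref{graph}--\ref{nose}. In (ii) we have $\bar
x>0$ because $\eta'(0^+)=0$ and $\eta'>0$. Theorem \ref{exist} is
proved.

\subsection{On the uniqueness of gravity currents}

From now on $(\Gamma,\psi)$ is any pair that satisfies $\mathbf{H}$ and
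$\mathbf{H}_1$. The function $\psi$ is bounded because its gradient is,
and the maximum principle gives $0<\psi<Qy$ in $\Omega$. We extend
$\psi$ by zero to $\overline S$. The first lemma is Benjamin's balance
of the flow force \cite{B}.

\begin{lemma}\label{force}
The relations (\ref{Qb}) hold, and $h\leq\frac12$.
\end{lemma}
\begin{proof}
Letting $y\to0$ along $\Gamma$ in (\ref{FB}) we see that $b\geq0$. In
particular $\nabla\psi$ is a nonzero normal vector on $\Gamma$. The
bounded field
\[
E=\Bigl(\tfrac12(\psi_y^2-\psi_x^2)+y+b,\ -\psi_x\psi_y\Bigr)
\]
has zero divergence in $\Omega$ and is tangent to the walls. It is
tangent to $\Gamma$ as well, since
$E\cdot\nabla\psi=\psi_x(y+b-\frac12|\nabla\psi|^2)$. Apply the
divergence theorem in $\Omega\cap\{|x|<R\}$ with a small disc around the
nose removed. Let the disc shrink and $R\to+\infty$. By (\ref{far}) we
get
\[
\frac{Q^2}{2}+\int_0^1(y+b)dy=\frac{Q^2}{2(1-h)}+\int_h^1(y+b)dy,
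\]
that is $Q^2=(1-h)(h+2b)$. Letting $x\to+\infty$ along $\Gamma$ in
(\ref{FB}) we also have $Q^2=2(h+b)(1-h)^2$. These two equations give
(\ref{Qb}), and $h\leq\frac12$ follows from $b\geq0$.
\end{proof}

We shall use the sliding method \cite{BN}. The next lemma deals with the
lack of compactness downstream. Fix $1<k<k'<1/Q$. As $x\to+\infty$ we
have $\psi_y\to1$, and $y+b\to\frac12$ on $\Gamma$. So there is $R>x_0$
such that, for $x\geq R$,
\begin{equation}\label{tail}
\psi_y\geq k'Q\ \text{ in }\Omega\cup\Gamma,\qquad
2k(y+b)>1\ \text{ on }\Gamma.
\end{equation}
By the first inequality each maximal vertical segment in
$\Omega\cap\{x\geq R\}$ reaches $T$. Hence this set has the form
$\{x\geq R,\ \eta(x)<y<1\}$ with $\eta$ of class $C^2$, and
$\psi\to(y-h)^+$ uniformly as $x\to+\infty$.

\begin{lemma}\label{comp}
Let $(\tilde\Gamma,\tilde\psi)$ be any gravity current of depth $h$. If
$\psi\leq\tilde\psi$ for $x=R$, then $\psi\leq\tilde\psi$ for $x\geq R$.
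\end{lemma}
\begin{proof}
For $\delta>0$ define
\[
u_\delta(x,y)=(1+k\delta)\psi(x,y-\delta)\quad\text{on}\quad
K_\delta=\{x\geq R,\ \eta(x)+\delta\leq y\leq1\}.
\]
From (\ref{tail}) and $\psi\leq Q$ we get
$\psi-u_\delta\geq(k'-k)Q\delta$ on $K_\delta$. Hence
$u_\delta<\tilde\psi$ at the points of $K_\delta$ with $x=R$ or $y=1$.
The same holds for large $x$, uniformly for $\delta$ bounded away from
zero, since $\tilde\psi-\psi\to0$.

Suppose that $u_\delta\geq\tilde\psi$ somewhere in $K_\delta$ for some
$\delta>0$. As $K_\delta$ is empty for $\delta\geq1$, by compactness
there is a largest such $\delta$. For this value
$u_\delta\leq\tilde\psi$ in $K_\delta$, with equality at a point
$P=(x,y)$ with $x>R$ and $y<1$. In the interior of $K_\delta$ both
functions are positive and harmonic, and each component of this interior
reaches $T$. By the strong maximum principle $P$ is not an interior
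point. Thus $y=\eta(x)+\delta$, $P\in\tilde\Gamma$, and $|\nabla
u_\delta(P)|\leq|\nabla\tilde\psi(P)|$. On the other hand (\ref{tail})
gives
\[
|\nabla u_\delta(P)|^2=2(1+k\delta)^2(\eta(x)+b)
>2(\eta(x)+\delta+b)=|\nabla\tilde\psi(P)|^2.
\]
This contradiction shows that $u_\delta<\tilde\psi$ in $K_\delta$ for
all $\delta>0$. It remains to let $\delta\to0$.
\end{proof}

We turn to Theorem \ref{unique}. Let $(\Gamma,\psi)$ and
$(\tilde\Gamma,\tilde\psi)$ be gravity currents of depth $h$, both with
nose at the origin. For $\tau>0$ set
$\psi^\tau(x,y)=\tilde\psi(x-\tau,y)$. Let $\Gamma^\tau$ be the
interface of this current and $D^\tau$ the closure of
$\{\psi^\tau=0\}\cap S$. We claim that $\psi\leq\psi^\tau$ in $S$ if and
only if
\begin{equation}\label{strict}
\begin{split}
&D^\tau\cap\overline\Omega\cap\{x\leq R\}=\emptyset,\\
&\psi(R,y)<\psi^\tau(R,y)\ \text{ for }\eta(R)\leq y<1,\qquad
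\psi_y(R,1)>\psi^\tau_y(R,1).
\end{split}
\end{equation}

If (\ref{strict}) holds, then $\psi\leq\psi^\tau$ for $x\geq R$ by Lemma
\ref{comp}, and for $x\leq R$ by the maximum principle in
$\Omega\cap\{x<R\}$.

Conversely, let $\psi\leq\psi^\tau$. Then $\psi^\tau-\psi$ is harmonic
and nonnegative in $\Omega$. If it vanished identically we would have
$\Gamma\subset\Gamma^\tau$, although the two noses are different. So it
is positive in $\Omega$. At a common point of $\Gamma$ and $\Gamma^\tau$
the two gradients would coincide, against Hopf's lemma. Hence
$\psi^\tau>0$ on $\Gamma$. On the bottom, $\overline\Omega$ occupies
$\{x\leq0\}$ and $D^\tau$ occupies $\{x\geq\tau\}$. Together with Hopf's
lemma at $(R,1)$ this gives (\ref{strict}), and the claim is proved.

The inequality $\psi\leq\psi^\tau$ is a closed condition on
$\tau\in(0,+\infty)$, while (\ref{strict}) is an open one. Moreover
(\ref{strict}) holds for large $\tau$. Indeed, then
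$D^\tau\subset\{x>R\}$ and $\psi^\tau(R,\cdot)$ is $C^1$ close to $Qy$,
whereas $\psi(R,y)<Qy$ for $\eta(R)\leq y<1$ and, by Hopf's lemma,
$\psi_y(R,1)>Q$. Therefore $\psi\leq\psi^\tau$ for all $\tau>0$, and so
$\psi\leq\tilde\psi$. Exchanging the two currents we obtain
$\psi=\tilde\psi$. With Lemma \ref{force} and Theorem \ref{exist} this
proves Theorem \ref{unique}.

\section{Examples}

We illustrate the theorems on the flows for which the problem was
originally posed. We begin by showing that von K\'arm\'an's corner flow
is the leading term of Benjamin's current at the nose.

\begin{proposition}
Let $h=\frac12$, and let $r,\alpha$ be polar coordinates centered at the
nose. Then, as $r\to0$ in $\Omega$,
\[
\psi=\frac23\,3^{1/4}\,r^{3/2}\sin\frac{3(\pi-\alpha)}{2}+o(r^{3/2}).
\]
\end{proposition}
\begin{proof}
By (\ref{Phi}) the derivative of $(-F)^{2/3}$ with respect to $z=x+iy$
is $-\frac23e^\Phi$. By (\ref{RePhi}) with $\theta_0=\pi/3$ we have
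$e^{3\Phi(0)}=3\sqrt3/2$. Integrating from the nose we get
$F=-\frac23\,3^{1/4}(-z)^{3/2}(1+o(1))$, and $\psi=\Im F$.
\end{proof}

Consider next a channel of height $d$, in which a fluid of density
$\rho_1$ runs along the bottom under a fluid of density $\rho_2<\rho_1$.
The reduced gravity is $g'=g(\rho_1-\rho_2)/\rho_2$. By Theorems
\ref{exist} and \ref{unique} a steady current of thickness $hd$ exists
if and only if $h\leq\frac12$, and its speed is
\begin{equation}\label{speed}
c=(1-h)\sqrt{g'd}.
\end{equation}
Benjamin's current is therefore the thickest and the slowest.

\smallskip
If the channel is turned upside down, the same equations describe the
light fluid advancing under the lid, with $g'=g(\rho_1-\rho_2)/\rho_1$.
For $\rho_2=0$ this is the problem, treated in \cite{B}, of an air
cavity that enters a long box as the water flows out. Corollary
\ref{Benj} shows that a steady cavity with a stagnation point at its tip
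exists and is unique. It moves with speed $\frac12\sqrt{gd}$, and the
region occupied by the air is convex.

\smallskip
Finally, let $0<\rho_2<\rho_1$ and keep the light fluid under the lid.
For a bore that runs into two layers at rest, the conservation laws fix
the speed $c$ and the downstream thickness $hd$ of the light layer, see
\cite{AT} and \cite{CWW1}:
\[
c^2=gd\,\frac{\sqrt{\rho_1}-\sqrt{\rho_2}}{\sqrt{\rho_1}+\sqrt{\rho_2}},
\qquad h=\frac{\sqrt{\rho_2}}{\sqrt{\rho_1}+\sqrt{\rho_2}}<\frac12.
\]
These values satisfy (\ref{speed}). Hence, for every density ratio,
there is exactly one gravity current with the speed and the depth of the
bores, and it leaves the lid tangentially. The value $h=\frac12$
corresponds to the Boussinesq limit $\rho_2/\rho_1\to1$. Thus the
currents expected at the end of the branch of bores of depression in
\cite{DV} and \cite{CWW2} do exist. Our argument does not use the bores,
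and we make no claim on whether they overturn.

\end{document}
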